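\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ZH}{\mathsf{Hilb}}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\ZS}{\mathsf{Sym}}
\newcommand{\Ob}{\mathsf{O}}
\newcommand{\QMod}{\mathrm{QMod}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title[K3 $\times$ curve and Hilbert schemes]{Gromov-Witten theory of $\text{K3} \times \text{curve}$ \\ and Hilbert schemes of points in all genera}
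\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a primitive curve class on a K3 surface $S$, we prove that the reduced Gromov-Witten invariants of $\Hilb^d(S)$ equal the relative Gromov-Witten invariants of $S \times C$, where $C$ varies over the moduli space of stable curves. The result holds for every $d$, every genus and any number of insertions. It gives the crepant resolution conjecture for $\Hilb^d(S)$ in these classes. As an application we prove the formula of Cao, Oberdieck and Toda for the genus $2$ invariants of $\Hilb^2(S)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
\subsection{Overview}
Let $S$ be a complex projective K3 surface. A map from a curve $C$ to the Hilbert scheme $\Hilb^d(S)$ determines a curve in $S \times C$ of degree $d$ over $C$. Oberdieck and Pandharipande \cite{K3xE} conjectured that the two counting problems have the same Gromov-Witten invariants when $C$ is $\p^1$ with three marked points and the class on $S$ is primitive. The main theorem of \cite{K3xP1} proves this for $d \leq 2$ and evaluates both sides as quasi-Jacobi forms. The case of arbitrary $d$ follows from work of Nesterov \cite{N1} and Oberdieck \cite{Marked}. See \cite{HAE} for the modular consequences and \cite{GT} for the symmetric product.

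In these results the curve $C$ is fixed, whereas a general Gromov-Witten invariant of $\Hilb^d(S)$ is an integral over the moduli of $C$. For the surface $\BC^2$ the correspondence with moving $C$ is a theorem of Pandharipande and Tseng \cite{PTs}. Their proof uses semisimplicity, which fails for a K3 surface. Pardon's theorem \cite{Pardon} on families of threefolds does not cover singular fibers or relative conditions, see the discussion in \cite{MCF}.

We prove the correspondence with moving $C$ in all genera and all degrees. As in \cite{K3xP1}, the class on $S$ is primitive. We do not treat imprimitive classes.

\subsection{The GW/Hilb correspondence}
Let $2g-2+N>0$, let $\beta \in H_2(S,\mathbb{Z})$ be effective, and let $\mu = (\mu_1, \dots, \mu_N)$ be cohomology weighted partitions of size $d$. As in \cite{K3xP1}, a weighted partition $\{ (m_i,\gamma_i) \}$ is identified with the Nakajima class
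\[ \frac{1}{|\Aut| \prod_i m_i} \prod_i \mathfrak{p}_{-m_i}(\gamma_i) v_{\varnothing} \in H^{\ast}(\Hilb^d(S)), \]
and $A$ is the class of an exceptional curve. We form three series of reduced invariants. The first is
\[ \ZH_{g,\beta}(\mu) = \sum_k \langle \mu_1, \dots, \mu_N \rangle^{\Hilb^d(S)}_{g, \beta + kA}\, y^k . \]

For the second, let $\CC \to \Mbar_{g,N}$ be the universal curve. Consider stable maps of class $(\beta,d)$ to the fibers of $S \times \CC \to \Mbar_{g,N}$, relative to the $N$ marked copies of $S$. The domain may be disconnected, but no connected component is contracted. We record its genus $g'$ by the number $b$ of free branch points,
\[ 2g'-2 = d(2g-2) + b + \textstyle\sum_j (d - l(\mu_j)), \]
and set
\[ \GW_{g,\beta}(\mu) = (-i)^{\sum_j (l(\mu_j) - d)} \sum_{b \geq 0} \langle \mu_1, \dots, \mu_N \rangle^{S \times \CC, \bullet}_{g', (\beta,d)}\, u^b . \]

The third series $\ZS_{g,\beta}(\mu)$ has the same prefactor. Its coefficient of $u^b/b!$ is the genus $g$ invariant of the orbifold $[S^d/\mathfrak{S}_d]$ with insertions $\mu_1, \dots, \mu_N$ and $b$ further insertions of the twisted sector of a transposition.

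\begin{thm} \label{main}
Let $\beta$ be primitive. For all $d \geq 1$ and $2g-2+N>0$, the series $\ZH_{g,\beta}(\mu)$ is a rational function of $y$, and
\[ \ZH_{g,\beta}(\mu) = \GW_{g,\beta}(\mu) = \ZS_{g,\beta}(\mu) \]
under the variable change $y = -e^{iu}$.
\end{thm}

The correspondence proven in \cite{K3xP1} is the first equality for $(g,N) = (0,3)$ and $d \leq 2$. The equality of the outer terms is the reduced form of the crepant resolution conjecture of Ruan and Bryan-Graber \cite{BG}.

\subsection{Genus $2$ curves in $\Hilb^2(S)$}
Suppose $S$ is elliptic with section $B$ and fiber $F$, and put $\beta_h = B + hF$. Let $z = iu$ and $p = e^z = -y$. We use the Eisenstein series $E_{2k} = 1 + O(q)$, the discriminant $\Delta = q\prod_m (1-q^m)^{24}$, the Weierstrass function $\wp = z^{-2} + \frac{1}{240}E_4 z^2 + \cdots$, and
\[ \Theta = (p^{1/2} - p^{-1/2}) \prod_{m \geq 1} \frac{(1-pq^m)(1-p^{-1}q^m)}{(1-q^m)^2} . \]
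We also write $G_2 = -E_2/24$ and $D_q = q\frac{d}{dq}$.

For $d \geq 2$ and $g \geq 2$, all invariants of $\Hilb^d(S)$ vanish unless $d=g=2$. The remaining case is a quasi-Jacobi form.

\begin{thm} \label{genus2}
The series $\sum_{h,k} \langle\ \rangle^{\Hilb^2(S)}_{2, \beta_h + kA}\, q^{h-1} y^k$ equals
\[ -\frac{\Theta^2}{\Delta} \left( \Big( \frac{5E_2^3 + 5E_2E_4}{384} - \frac{E_6}{96} \Big) \wp + \frac{25 E_2^4}{6144} + \frac{7 E_2^2 E_4}{3072} + \frac{E_2E_6}{1152} - \frac{13 E_4^2}{18432} \right). \]
\end{thm}

Cao, Oberdieck and Toda \cite{COT} found this formula assuming the modularity and holomorphic anomaly conjectures of \cite{HAE}. It underlies their analogue of the Yau-Zaslow formula for holomorphic symplectic fourfolds.

\subsection{Plan of the paper}
Section~\ref{prelim} reduces Theorem~\ref{main} to three cases: genus $0$, degree $2$, and genus $1$. Genus $0$ is treated in Section~\ref{zero} and degree $2$ in Section~\ref{two}. Genus $1$ takes most of the work. In Section~\ref{one} we express the invariants of a K3 surface through those of a rational elliptic surface and of $\p^1 \times E$, and we settle the rational case. In Section~\ref{abelian} we treat $\p^1 \times E$ by a multiple cover formula for stable pairs. Theorem~\ref{genus2} is proven in Section~\ref{last}.

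\section{Stable pairs and first reductions} \label{prelim}
\subsection{The two threefold theories}
For a nonsingular projective surface $Y$, relative stable maps and relative stable pairs on $Y \times \CC$ both define classes
\[ \Omega_{g,N} : H^{\ast}(\Hilb^d(Y))^{\otimes N} \to H^{\ast}(\Mbar_{g,N}). \]
They satisfy the splitting axiom by the degeneration formula \cite{Li, LW}. We normalize the generating series as in \cite{PP, PTs}. An invariant is said to \emph{agree} if its stable pairs series is rational and becomes its stable maps series under $y = -e^{iu}$.

For a K3 surface we use the reduced class if $\beta \neq 0$ and the ordinary class if $\beta = 0$. In a splitting or degeneration of a reduced class, exactly one factor is reduced \cite{MPT}. For stable pairs, the ordinary class vanishes unless the pair is pulled back from $S$ \cite{N1}.

Nesterov's reduced wall-crossing formula \cite{N1} states that the stable pairs invariant differs from $\ZH_{g,\beta}(\mu)$ by a degree $0$ invariant of $\Hilb^d(S)$ with one further insertion. For degree reasons this insertion is a multiple of the unit. The difference therefore vanishes by the string equation. So the first equality of Theorem~\ref{main} says that the integrals of $\Omega_{g,N}$ agree.

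\subsection{Descendents}
The descendents $\ch_k(\gamma)$, $k \geq 2$, of stable pairs are the K\"unneth components of the Chern character of the universal sheaf. Pandharipande and Pixton \cite{PP} attach to a product $f$ of descendents an insertion $\overline{f}$ for stable maps. It is a sum over set partitions of the factors. Each block contributes a universal combination of descendents supported on the small diagonal of the expanded threefold, weighted by the product of its classes $\gamma$ and by Chern classes of the logarithmic tangent bundle. The rule is multilinear and compatible with degenerations. We need no explicit formula for it, and we omit the bar.

A \emph{fiber descendent} is a polynomial $f$ in the symbols $\ch_k(\gamma)$ with $\gamma \in H^{\ast}(Y)$. It can be inserted along $Y \times \{x\}$ for a nonsingular point $x$ of the curve. It also defines a class $f \in H^{\ast}(\Hilb^d(Y))$, and every class arises in this way \cite{LQW}. The symbol $\ch_k(\gamma)$ has degree $k - 2 + \deg_{\BC}\gamma$.

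Consider $Y \times \p^1$ relative to $Y \times \{\infty\}$, with $f$ inserted at $0$. Let $\BC^{\ast}$ act on $\p^1$ with tangent weight $\zeta$ at $0$. The equivariant invariants define the \emph{cap}
\[ K(f;\zeta) \in H^{\ast}(\Hilb^d(Y))[\zeta], \]
a series in the curve class and in $y$ or $u$. We use three known results.
\begin{enumerate}
\item[(A)] Let $S$ be a K3 surface and let $\beta$ be primitive or zero. The descendent invariants of $S \times \p^1$, relative to any number of fibers, agree \cite{Marked, PP}.
\item[(B)] For toric $Y$, the caps agree equivariantly for the full torus \cite{PP}.
\item[(C)] For $Y = \BC^2$, the equivariant classes $\Omega_{g,N}$ agree and form a cohomological field theory with unit \cite{PTs}.
\end{enumerate}

\subsection{The symmetric product}
\begin{prop} \label{sym}
For primitive $\beta$ we have $\GW_{g,\beta}(\mu) = \ZS_{g,\beta}(\mu)$.
\end{prop}
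\begin{proof}
We may assume $\beta$ is irreducible. The wall-crossing formula of \cite{N2} expresses relative invariants as orbifold invariants with any number of further insertions $[\zeta I(\zeta) - \zeta]_{+}$ at $\zeta = -\psi$. Here $I$ is the localization contribution of the $\BC^{\ast}$-fixed maps to $S \times \BC$. The term of $I$ with one simple ramification gives the $b$ transpositions in $\ZS$.

The formula is proven by localization on a master space. The $2$-form of $S$ gives a surjective invariant cosection there, and on each fixed locus exactly one factor carries $\beta$. Hence the formula holds with that factor reduced.

The class $0$ part of $I$ is homogeneous of degree $0$. Consider a connected component of a fixed map, with $l$ branches of total degree $m$ meeting a contracted curve of genus $g_0$. Mumford's relation gives
\begin{equation} \label{mumford} e(\mathbb{E}^{\vee} \otimes T_S) = c_2(S)^{g_0}. \end{equation}
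So the component contributes a class of orbifold degree $(m-l) + 2(l-1) + 2g_0$. This is at most $1$ only for a trivial sheet or a simple ramification. Thus class $0$ gives no other insertion.

The reduced part of $I$ is homogeneous of degree $-1$. It gives a multiple of the unit, which contributes nothing by the string equation.
\end{proof}

Proposition~\ref{sym} proves Theorem~\ref{main} for $d=1$. It also shows that all three series satisfy the same string and divisor equations. The dimension constraint is
\[ \textstyle\sum_j (\deg \mu_j - 1) = (2d-3)(1-g) + 1 . \]
The cases left are therefore $g=0$, the case $d=2$, and $g=1$ with one insertion of degree $2$.

\section{Calculations in genus $0$} \label{zero}
We combine (A) with the commutativity equations of Losev and Manin \cite{LM}. The reconstruction step follows Hertling and Manin \cite{HM}.

\begin{prop} \label{g0}
Theorem~\ref{main} holds for $g=0$.
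\end{prop}
\begin{proof}
Take $\beta$ irreducible. Add the class $0$ theory to $\epsilon$ times the class $\beta$ theory, where $\epsilon^2=0$. The sum satisfies the ordinary splitting axiom. Let $H = H^{\ast}(\Hilb^d(S))$, and choose linearly independent algebra generators $f_i = \ch_{k_i}(\gamma_i)$ of $H$.

In both theories define a series $T(\tau,t)$ of endomorphisms of $H$, for $\tau \in H$, by
\[ (Ta,b) = \sum_{n \geq 0} \frac{1}{n!} \Big\langle a, b, \tau^{\otimes n} \,\Big|\, \exp \sum_i t_i f_i \Big\rangle . \]
The relative conditions $a,b$ lie over two points $0,\infty$, and we integrate over $\Mbar_{0,n+2}$. Each descendent is inserted at a moving point of the curve. For $n=0$ the target is the rubber, and we omit the term constant in $(\tau,t)$. For stable maps the exponential becomes the exponential of the sum of all blocks, and each block lies over a single moving point.

Two moving points $x,x'$ together with $0,\infty$ have a cross ratio in $\p^1$. We apply the degeneration formula over $x/x' = 0$ and over $x/x' = \infty$. This shows that all first partial derivatives of $T$ commute with each other.

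Put $\sigma = T(\tau,t)1$. The string equation gives $\sigma(\tau,0) = \tau$, so $(\sigma,t)$ are coordinates. In these coordinates $\partial_{t_i}T$ kills $1$. It also commutes with the operators $\partial_{\sigma}T$, for which $1$ is a cyclic vector. Hence it is zero, and
\begin{equation} \label{DW} T(\tau,t) = T(\sigma(\tau,t),0). \end{equation}

Fixing the position of one descendent identifies $\partial_{t_i}T(0,t)$ with an invariant of $S \times \p^1$ relative to $0$ and $\infty$. By (A), both $T(0,t)$ and $\sigma(0,t)$ agree. By \eqref{DW}, the function $T(\tau,0)$ agrees along the formal submanifold $V = \{ \sigma(0,t) \}$. Modulo $\epsilon$, the tangent vectors of $V$ at $0$ are the $f_i$.

Choose coordinates $(t,w)$ on $H$ with $V = \{w=0\}$. Since the $f_i$ generate $H$, the vector $1$ is cyclic for the algebra generated by the $\partial_{t_i}T$. The operator $\partial_{w_j}T$ commutes with this algebra and sends $1$ to $\partial_{w_j}\tau$. These conditions determine it. Hence $T$ modulo $(w)^m$ determines $T$ modulo $(w)^{m+1}$ by rational operations. By induction, $T(\tau,0)$ agrees everywhere.
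\end{proof}

\section{Calculations in degree $2$} \label{two}
The weights in the following proof appear in the genus $0$ calculations of Graber \cite{Graber} and Wise \cite{Wise} for the projective plane.

\begin{prop} \label{d2}
Theorem~\ref{main} holds for $d=2$.
\end{prop}
\begin{proof}
Take $\beta$ irreducible. Let $X = \Hilb^2(S)$, with exceptional divisor $\rho : \Sigma \to S$. The cohomology of $X$ is spanned by pullbacks from $S^2/\mathfrak{S}_2$ and the classes $(2,\alpha) = \frac12 [\Sigma] \cdot \rho^{\ast}\alpha$.

Degenerate $X$ to the normal cone of $\Sigma$, and $[S^2/\mathfrak{S}_2]$ to the normal cone of the diagonal. Removing the generic stabilizer along the double locus does not change relative invariants \cite{AF}. The two degenerations then have the form
\[ X \cup_{\Sigma} P \quad \text{and} \quad X \cup_{\Sigma} P', \]
where $P$ and $P'$ are bundles over $S$ with fibers $\mathbb{F}_2$ and $\p(1,1,2)$. The insertions $(2,\alpha)$ specialize to $P$ and $P'$.

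A curve in $P$ or $P'$ over a class $\beta'$ on $S$ contributes $2\beta'$ to $\beta$. Hence $\beta'=0$. So the reduced factor is an invariant of $(X,\Sigma)$ in both degeneration formulas, and it remains to compare fiber classes of $P$ and $P'$.

Consider a connected curve of genus $g_0$ in a fiber class, with contact partition $\eta \neq \varnothing$ along $\Sigma$. An insertion pulled back from $S^2/\mathfrak{S}_2$ restricts to a pullback from $S$, and gives zero by the string equation. With the other insertions imposed, the virtual dimension relative to $S$ is
\[ g_0 - 1 + |\eta| + l(\eta) \]
in both geometries. The remaining obstruction \eqref{mumford} is pulled back from $S$. The relative evaluation map takes values in a fiber power of $\Sigma \to S$, of relative dimension $l(\eta)$. The pushforward therefore vanishes unless $g_0=0$ and $\eta = (1)$.

In $\mathbb{F}_2$ the classes with $\eta=(1)$ are the ruling plus $j$ times the negative section. Deforming to $\p^1 \times \p^1$ relative to the diagonal shows that the invariant through a point of the relative divisor is $1$ for $j=0,1$, and $0$ otherwise. The class contributes $j - \frac12$ to $k$. So the total weight is $y^{1/2} + y^{-1/2}$, and each insertion $(2,\alpha)$ acts on it by $-\alpha \, y\frac{d}{dy}$.

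In $\p(1,1,2)$ the corresponding invariant with $2j+1$ twisted points is $(-1/4)^j$ \cite{Wise}. So the total weight is $2\sin(u/2)$. With our prefactor, each insertion $(2,\alpha)$ acts by $\alpha\, i \frac{d}{du}$. The weights and the operators coincide for $y^{1/2} = -ie^{iu/2}$.

Only finitely many classes on $(X,\Sigma)$ contribute, so the sums are finite.
\end{proof}

\section{Calculations in genus $1$} \label{one}
\subsection{Caps}
Let $(C,x)$ vary over $\Mbar_{1,1}$, and let $\lambda$ be the Hodge class. Consider $Y \times C$ with \emph{no} relative divisor, and insert a fiber descendent $f$ at $x$. This defines a class $\langle f \rangle^Y \in H^{\ast}(\Mbar_{1,1})$. Degeneration of $C$ to the normal cone of $x$ gives
\begin{equation} \label{light} \langle f \rangle^Y = \Omega_{1,1}\big( K(f;-\lambda) \big). \end{equation}

\begin{lemma} \label{K3cap}
Let $Y=S$, let $\beta$ be primitive and let $d \geq 0$. If $\deg f = 1$, then $\langle f \rangle^S$ agrees. If $\deg f = 2$, then $\langle f \rangle^S$ agrees if and only if $\Omega_{1,1}(f)$ does.
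\end{lemma}
\begin{proof}
We first show that the caps agree modulo $\zeta^2$. For degree reasons $K(1;\zeta)=1$. Let $f_1$ be a single descendent, and use $[0] = [\infty] + \zeta$ in its insertion. We obtain
\[ K(f_1 f';\zeta) = M(f_1) K(f';\zeta) + \zeta K' . \]
Here $M(f_1)$ is the rubber operator with insertion $f_1$, which does not depend on $\zeta$. The term $K'$ is the cap in which $f_1$ carries the unit class of $\p^1$. Both $M(f_1)$ and $K'|_{\zeta=0}$ agree by (A). The claim follows by induction on the number of factors.

In \eqref{light}, every integral against $\lambda$ is a genus $0$ invariant, so it agrees. This settles $\deg f=1$. For $\deg f = 2$ two terms remain. One is $\Omega_{1,1}(f)$ in class $\beta$, since $K(f;0) = f$ in class $0$. The other is a class $0$ invariant with one divisor insertion. It vanishes for maps by \eqref{mumford}, and for pairs because $c_{2d-1}(\Hilb^d(S))=0$.
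\end{proof}

\subsection{Rational surfaces}
We use Getzler's relation to pass from genus $0$ to genus $1$, as Dubrovin and Zhang \cite{DZ} do for semisimple theories.

\begin{prop} \label{rational}
For a rational elliptic surface $Y$, all $\langle f \rangle^Y$ agree.
\end{prop}
\begin{proof}
Deform $Y$ to a toric surface and work in localized equivariant cohomology. By (B) and \eqref{light} it suffices to compare $\Omega$ in genus $0$ and $1$. In these genera tautological classes are combinations of strata, so primary invariants suffice.

In class $0$ the theory is a direct sum, over the distributions of $d$ points among the fixed points of $Y$, of products of theories of $\BC^2$. It agrees by (C). The three-point invariants of genus $0$ agree in every class. Indeed, the vectors $K(f;0)$ span, and inserting $K(f;0)$ and $K(f';0)$ in $\Omega_{0,3}$ gives $K(ff';0)$.

Let $L$ be an ample class, and let $\pi$ forget the last marking. The degeneration that gave \eqref{light} also gives, in total class $\beta$,
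\begin{align*}
\pi_{\ast} \Omega_{g,N+1}\big(\dots, K(\ch_2(L);-\psi_{N+1})\big) &= (L \cdot \beta)\, \Omega_{g,N}(\dots), \\
\pi_{\ast} \Omega_{g,N+1}\big(\dots, K(1;-\psi_{N+1})\big) &= 0 .
\end{align*}
We argue by induction on $L \cdot \beta > 0$. These two equations, the WDVV equation and Getzler's relation are linear in the invariants of class $\beta$, with coefficients that agree. It suffices to show that the homogeneous system has only the zero solution. This gives rationality as well as equality.

Let $U_0(\tau)$ and $U_1(\tau)$ be the potentials of a solution, where $U_0$ has order at least $4$. Write $L$ also for the class $\ch_2(L)$. Then $\partial_L U_g = (L \cdot \beta) U_g$ and $\partial_1 U_g = 0$, up to unstable terms.

Let $\ast$ be the big quantum product in class $0$. On each direct summand, $L\ast$ is a scalar independent of $\tau$. The WDVV equation for the Hessian $T$ of $U_0$ reads
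\[ (L \cdot \beta) [T, a\ast] + [L\ast, \partial_a T] = 0 . \]
Suppose $T \neq 0$, and let $T_m$ be its term of lowest order. The equation in order $m-1$ shows that $T_m$ commutes with $L\ast$. In order $m$, the first summand then lies in the kernel of $\mathrm{ad}(L\ast)$ and the second in its image. Since $L\ast$ is diagonalizable, both vanish. So $T_m$ commutes with all multiplications at $\tau=0$ and kills $1$. This forces $T_m=0$, a contradiction.

Now let $e$ be the sum of the units of some of the direct summands. Insert $e$ at all four markings of Getzler's relation \cite{Getzler}. Its terms with a genus $1$ vertex are
\[ 12 \delta_{2,2} - 4\delta_{2,3} - 2\delta_{2,4} + 6\delta_{3,4}. \]
The last two vanish by the string equation in class $0$. The first two have $3$ and $12$ components, and give $(36-48)\partial_e^2 U_1 = 0$. Polarization yields $\partial_L^2 U_1 = 0$. Hence all derivatives of $U_1$ vanish.
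\end{proof}

\subsection{A product formula}
Let $Y_0 = \p^1 \times E$, let $Y_1$ be a rational elliptic surface, and let $Y_2$ be an elliptic K3 surface. Each has a section $B$, a fiber class $F$, and a fiber isomorphic to $E$. We use the degenerations
\begin{equation} \label{degen} Y_{e+e'} \leadsto Y_e \cup_E Y_{e'}, \qquad e,e' \in \{0,1\}, \end{equation}
in which the base $\p^1$ breaks into two components. They were applied to fixed threefolds in \cite{MPT}. For us $C$ degenerates as well, and the next lemma keeps the two degenerations apart.

Consider curves of class $(B+hF,d)$ in $Y_e \times C$. Here $C$ is a nonsingular genus $1$ curve or a cycle of rational curves. For $e=0$ we sum over the component of the class in $H_1(E) \otimes H_1(C)$.

\begin{lemma} \label{horizontal}
Exactly one component of such a curve dominates the base $\p^1$. It is the product of a section with a nonsingular point $c \in C$.
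\end{lemma}
\begin{proof}
The first claim holds because the degree over $\p^1$ is $1$. The pushforward of the curve to $\p^1 \times C$ is the divisor of a perfect complex, hence is Cartier. On a general $\{t\} \times C$ it has degree $1$, so it is a nonsingular point $c_t$. The points $c_t$ are linearly equivalent, and therefore equal.
\end{proof}

Let $M(Y_e)$ be the moduli space of maps or pairs, with a point $x \in C$, for which the section is $B$. More precisely, the determinant of the pushforward to $Y_e$ is a morphism from the derived moduli space to the derived Picard stack of $Y_e$ \cite{STV}. We take its fiber product with
\begin{equation} \label{pic} \Pic(\p^1) \to \Pic(Y_e), \qquad \mathcal{L} \mapsto \CO(B) \otimes \mathcal{L}. \end{equation}
For $e=0$ this fixes the section, and for $e=1$ it changes nothing. For $e=2$ it removes a trivial quotient of the obstruction sheaf, as we check in Step 2 below. This gives the reduced class, which does not depend on the surjective cosection used.

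In each case the virtual dimension is $2$. The points $c,x$ define a map to $\Mbar_{1,2}$, viewed as the universal curve over $\Mbar_{1,1}$. Let $I^{Y_e}(f)$ be the pushforward to $\Mbar_{1,2}$ of the virtual class with $f$ inserted at $x$. We sum with weight $q^h \tilde{q}^d y^{\chi(\CF)-1}$ for pairs and $q^h \tilde{q}^d u^{2g'}$ for maps. Define $I^{Y_e/E}$ in the same way, relative to $E \times C$.

\begin{prop} \label{product}
Let $f_j = \ch_{k_j}(\gamma_j)$, where the $\gamma_j$ are even classes on the total space of \eqref{degen}. In both theories,
\[ I^{Y_{e+e'}}(f_1 \cdots f_n) = \sum_{J \subset \{1, \dots, n\}} I^{Y_e/E}\Big(\prod_{j \in J} f_j\Big) \cup I^{Y_{e'}/E}\Big(\prod_{j \notin J} f_j\Big). \]
\end{prop}
\begin{proof}
\textbf{Step 1: properness.} We expand the surface and the curve $C$ independently. We require the support to avoid the product of their singular loci, and we impose the usual conditions of \cite{Li, LW} along the rest of the singular locus. Lemma~\ref{horizontal} applies on each component of the expanded surface.

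Consider an object over the fraction field of a discrete valuation ring. Away from finitely many points $t_j$ of the base curve, it is just the embedded curve $B \times \{c\}$. After base change, expand the surface so that the $t_j$ specialize to nonsingular, non-relative points of the base.

Now keep this projective family of surfaces fixed and expand $C$, keeping $c$ and $x$ nonsingular. For maps, the properness theorem of \cite{Li} gives a predeformable limit. A pair defines a map from the generic fiber of $C$ to the relative Hilbert scheme of points. Mark $x$ and the points over which the pair is not a flat family of subschemes. Take the stable limit of this map and contract its rational tails. On the resulting family of threefolds, take the limit in the projective moduli space of stable pairs. A flat family of pairs is determined by its restriction to the complement of finitely many closed points. So near the nodes of $C$ this limit is the given flat family of subschemes.

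In both theories the limit near the double curves of the surface is $B \times \{c\}$, by our choice of the first expansion. Hence the limit is admissible. Contracting trivial components makes it stable. Two stable limits coincide on a common expansion, and hence are equal. Boundedness follows as in \cite{Li, LW}. The same argument applies to $Y_e/E$.

\textbf{Step 2: gluing.} At a double curve, two objects are glued at one reduced point of $E \times C$ which is nonsingular. So the derived moduli space of the union is the fiber product of those of the two sides over the space of such points. The derived Picard stack of the union is the fiber product over $\Pic(E)$. After the base change \eqref{pic}, the two conditions in the direction of $E$ cancel. What remains is the fiber product over the smooth stack of triples $(C,c,x)$.

The two factors are quasi-smooth, since $H^2(\CO_{Y_e})=0$ for $e \leq 1$. So the fiber product is quasi-smooth, and by openness so are the nearby fibers. As in \cite{Li, LW}, the virtual class specializes to the sum of these fiber products over all splittings of the discrete data. Each descendent is the sum of its parts on the two sides.

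\textbf{Step 3: separating the expansions of $C$.} The two sides still share an expansion of $C$. Contracting the components on which one side is trivial gives a map to $M(Y_e/E) \times M(Y_{e'}/E)$.

These two spaces have perfect obstruction theories relative to Artin stacks $\mathfrak{K}$ and $\mathfrak{K}'$ that are flat over $\Mbar_{1,2}$. For pairs, $\mathfrak{K}$ parametrizes the expansions of $(C,c,x)$. For maps it also records the domain and its logarithmic map to the Artin fan of $C$. The glued space, with its obstruction theory, is the base change of the product along $\mathfrak{D} \to \mathfrak{K} \times \mathfrak{K}'$. Here $\mathfrak{D}$ parametrizes common expansions in which no component is contracted on both sides.

The map $\mathfrak{D} \to \mathfrak{K} \times_{\Mbar_{1,2}} \mathfrak{K}'$ is proper. It is an isomorphism where $C$ is nonsingular, and this locus is dense on both sides by flatness. By the pushforward formula \cite{Costello, HW}, the glued virtual class maps to the pullback of the product class along the diagonal of $\Mbar_{1,2}$. This is the argument of Behrend's product formula \cite{Behrend}, and it gives the stated cup product.
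\end{proof}

\subsection{Reduction to $\p^1 \times E$}
Put $\delta = \ch_3(1)$ and $D = \ch_2(F)$. Let $\alpha \in \{B,F\}^{\perp}$ be a class on $Y_1$ with $\alpha^2 \neq 0$. Extend it by zero over the other component of \eqref{degen}.

The invariants of $(S,\beta)$ are preserved by monodromy. So those linear in $\gamma \in H^2(S)$ are multiples of $\gamma \cdot \beta$, and those quadratic in $\gamma$ are combinations of $\gamma^2$ and $(\gamma \cdot \beta)^2$. By Lemma~\ref{K3cap}, it therefore remains to compare $\langle f \rangle^S$ for the seven insertions
\begin{gather}
\ch_2(\pt), \quad \ch_3(F), \quad D^2, \quad \ch_2(\alpha)^2, \label{easy} \\
\ch_4(1), \quad \delta D, \quad \delta^2, \label{hard}
\end{gather}
where $\pt$ is the point class.

The series $I^{Y_e}(1)$ is an invertible scalar. For $\deg f=2$ define
\[ \Ob_e(f) = \frac{1}{I^{Y_e}(1)} \int_{\Mbar_{1,2}} I^{Y_e}(f). \]
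Let $a_e$ be the degree of $I^{Y_e}(\delta)/I^{Y_e}(1)$ on a fiber of $\Mbar_{1,2} \to \Mbar_{1,1}$. Our weights differ from the normalization of Section~\ref{prelim} by a factor that cancels in these ratios. Call a quantity $v_e$ \emph{affine} if $v_0 + v_2 = 2v_1$.

\begin{cor} \label{affine}
In both theories, $\Ob_2(f) = \Ob_1(f)$ for $f$ in \eqref{easy}, and $\Ob_0(D^2) = \Ob_1(D^2)$. The following quantities are affine:
\[ a_e, \quad \Ob_e(\ch_4(1)), \quad \Ob_e(\delta D), \quad \Ob_e(\delta^2) - 2a_e \Ob_e(\delta D) + a_e^2 \Ob_e(D^2). \]
\end{cor}
\begin{proof}
Let $\kappa_e(f_1, \dots, f_n)$ be the coefficient of $t_1 \cdots t_n$ in $\log I^{Y_e}(\exp \sum t_j f_j)$. By Proposition~\ref{product} it is a sum of contributions from the two sides of \eqref{degen}. Hence it is affine if all $f_j$ are descendents of $1$.

Descendents of $F$ and $\pt$ may be placed on either side. If one of them occurs, $\kappa_e$ is therefore independent of $e$. Likewise $\kappa_2 = \kappa_1$ for descendents of $\alpha$. Since
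\[ \Ob_e(f_1f_2) = \int \kappa_e(f_1,f_2) + \kappa_e(f_1)\kappa_e(f_2), \]
all claims except the last follow.

By Lemma~\ref{horizontal}, $D$ is the sum of the divisor $x=c$ and a class pulled back from the moduli space without $x$. That space has virtual dimension $1$. It follows that $\kappa_e(D,D)=0$ and that $\kappa_e(D)$ has fiber degree $1$. So $\kappa_e(\delta) - a_e\kappa_e(D)$ is a multiple of $\lambda$, and its square is zero. The last quantity thus equals $\int \kappa_e(\delta,\delta) - 2a_e \kappa_e(\delta,D)$, which is affine.
\end{proof}

For $e=1,2$ the series $I^{Y_e}(1)$ is $\langle D \rangle^{Y_e}$. Together with Lemma~\ref{K3cap} and Proposition~\ref{rational}, the corollary settles \eqref{easy}. It also shows that $a_0$ and $\Ob_0(D^2)$ agree.

Consequently, the three series $\Ob_2(f)$ with $f$ in \eqref{hard} agree modulo a power of $\tilde{q}$ if and only if the three series $\Ob_0(f)$ do. We know that $\langle f \rangle^S$ agrees for $d = 0,1,2$. Hence
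\begin{equation} \label{low} \Ob_0(f) \text{ agrees modulo } \tilde{q}^3 \text{ for } f \text{ in } \eqref{hard}. \end{equation}

\section{The surface $\p^1 \times E$} \label{abelian}
\subsection{Reduction to abelian surfaces}
Fix $f$ in \eqref{hard}. Let $\mathsf{F}_d$ be the coefficient of $\tilde{q}^d$ in $\int I^{Y_0}(f)$.

For nonsingular $C$ the threefold is $\mathsf{A} \times \p^1$, with $\mathsf{A} = E \times C$. Integration over $x$ replaces a product of two descendents at $x$ by their product along the diagonal of $C$. This diagonal is the pullback, under the difference map of $\mathsf{A}$, of the point class $\nu \in H^2(C) \subset H^2(\mathsf{A})$. The resulting insertion makes sense for every abelian surface $\mathsf{A}$ and every $\nu \in H^2(\mathsf{A})$. It is homogeneous of degree $j$ in $\nu$, where $j=0$ for $\ch_4(1)$ and $j=1$ otherwise.

Integrate this insertion over the reduced class of the curves of class $(\gamma,1)$ that contain $\{0\} \times \p^1$. By deformation invariance, the result has the form
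\[ (\nu \cdot \gamma)^j\, \varphi(\gamma^2/2, \operatorname{div} \gamma), \]
where $\operatorname{div}$ is the divisibility and $\varphi$ is a series in $y$ or $u$.

\begin{lemma} \label{NL}
In both theories, for $d \geq 1$,
\[ \mathsf{F}_d = d^j \sum_{h \geq 0} q^h \Big( -\frac{1}{24} \varphi\big(hd, \gcd(h,d)\big) + \sum_{s} \varphi\big(hd - \deg s, \gcd(h,d,\operatorname{div} s)\big) \Big). \]
The inner sum is over isomorphism classes of isogenies $s : C \to E$.
\end{lemma}
\begin{proof}
The determinant of the pushforward to $E \times C$ defines a pointed map $s : (C,c) \to (E,0)$. This is a morphism from $M(Y_0)$ to the derived moduli space of such maps over $\Mbar_{1,1}$. The derived group of maps $C \to E$ acts by translation on both moduli problems, and the morphism is equivariant for multiplication by $d$. It is therefore surjective on obstruction spaces, hence quasi-smooth. So the virtual class of $M(Y_0)$ is a virtual pullback.

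Isogenies are reduced isolated points without automorphisms. The locus $s=0$ is $\Mbar_{1,1}$ with virtual class $-\lambda$, of degree $-1/24$. The fiber over $(C,s)$ is the reduced moduli space above. Its class $\gamma$ is the sum of $h[E] + d[C]$ and the class of $s$ in $H_1(E) \otimes H_1(C)$. Thus $\gamma^2/2 = hd - \deg s$ and $\nu \cdot \gamma = d$.
\end{proof}

There are $\sum_{r | m} r$ isogenies of degree $m$. The weights in Lemma~\ref{NL} therefore have generating series $G_2$.

\subsection{A multiple cover formula}
We use the double cosection argument of Pandharipande and Thomas \cite{KKV}. It was combined with universality in \cite{Quot, MCF} to prove related multiple cover formulas.

\begin{prop} \label{mcf}
For stable pairs there is an integer $w$, depending only on $f$, such that
\[ \varphi(n,r)(p) = \sum_{a | r} a^w \varphi(n/a^2,1)(p^a), \qquad p = -y. \]
\end{prop}
\begin{proof}
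We localize with respect to the $\BC^{\ast}$-action on $\p^1$. Near $0 \in \p^1$ a fixed pair is a graded module $\bigoplus_m \CF_m$ on $\mathsf{A}$. Equivalently, it is a chain of complexes
\[ \cdots \to I_m \xrightarrow{\ t\ } I_{m+1} \to \cdots, \]
where $I_m = [\CO \to \CF_m]$ for $m \geq 0$ and $I_m = \CF_m[-1]$ for $m<0$. We have $I_m = 0$ for $m \ll 0$, and $I_m$ is the ideal $\mathfrak{m}$ of the origin for $m \geq m_0$.

Let $Q_m$ be the cone of $I_{m-1} \to I_m$. By purity, all $I_m$ and $Q_m$ lie in the heart consisting of complexes whose $H^0$ has no $0$-dimensional subsheaf and whose $H^1$ is $0$-dimensional. In particular, if some $t$ is split surjective then it is an isomorphism. The same description applies near $\infty$.

\smallskip \noindent \textbf{Step 1: cosections.} The obstruction to deforming $\det I_m$ is a cosection $\sigma_m$ of the fixed obstruction theory. The reduced class is formed with the sum of the $\sigma_m$ at $0$ and $\infty$. If $Q_{m+1}=0$, then $\sigma_m = \sigma_{m+1}$. Let
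\[ J = \{ m \mid I_m \neq 0,\ Q_{m+1} \neq 0 \}. \]
We claim that the $\sigma_m$, $m \in J$, are linearly independent at every point.

The obstruction space surjects onto the kernel of
\[ \bigoplus_{m<m_0} \Ext^2(I_m,I_m) \to \bigoplus_{m<m_0} \Ext^2(I_m,I_{m+1}). \]
Suppose $\sum r_m \sigma_m = 0$, with $r_m=0$ for $m \notin J$. By Serre duality there are $h_m \in \Hom(I_{m+1},I_m)$ with
\[ t h_{m-1} - h_m t = r_m \, \mathrm{id}_{I_m} \qquad (m<m_0). \]
The endomorphism $th_{m_0-1}$ of $\mathfrak{m}$ is a scalar. Assume that $th_m$ is a scalar $\ell$ plus a nilpotent. If $\ell=0$, then $h_mt$ is nilpotent. If $\ell \neq 0$, then $t : I_m \to I_{m+1}$ is an isomorphism and $h_mt$ is conjugate to $th_m$. In both cases $th_{m-1}$ is $\ell + r_m$ plus a nilpotent.

By descending induction this description holds for all $m$, and $\ell=0$ whenever $m \in J$. If $r_m \neq 0$, all maps $t$ below $I_m$ would be isomorphisms. This contradicts $I_m \neq 0$ and proves the claim.

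If the sets $J$ at $0$ and $\infty$ have two or more elements in total, the reduced obstruction sheaf has a surjective cosection. The fixed locus then contributes zero \cite{KL}.

\smallskip \noindent \textbf{Step 2: scaling.} On the remaining loci the pair is trivial near one fixed point, say $\infty$. Near $0$ the only nonzero cones are $Q_0$ and $G = Q_a$, for some $a>0$. The locus $N$ parametrizes pure $1$-dimensional sheaves $G$ with a generically surjective map $\mathfrak{m} \to G$. If $G$ has class $\gamma'$ and Euler characteristic $k'$, then
\[ \gamma = a\gamma', \qquad \chi(\CF)-1 = ak'. \]
Neither $N$ nor its tangent complex $V = R\Hom([\mathfrak{m} \to G],G)$ depends on $a$.

Let $\mathfrak{t}$ be the character of $t$. In $K$-theory the sheaf $\CF$ is
\[ \CO_{\{0\} \times \p^1} + (1 + \mathfrak{t} + \dots + \mathfrak{t}^{a-1})G . \]
Hence the virtual normal bundle is
\[ (\mathfrak{t} + \dots + \mathfrak{t}^{a-1}) V - (\mathfrak{t}^{-1} + \dots + \mathfrak{t}^{-a}) V^{\vee}. \]
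The rank of $V$ is congruent to $k'$ modulo $2$. So the inverse Euler class is $(-1)^{(a-1)k'} e(V^{\vee} \mathfrak{t}^{-a})$. The sign turns the weight $y^{ak'}$ into $(-p^a)^{k'}$.

Each descendent on $N$ is obtained from its value for $a=1$ by multiplying the equivariant parameter by $a$. There is one more factor $a$ for each $\ch_3$ or $\ch_4$, since these carry the unit class of $\p^1$. The integral has degree $0$ in the equivariant parameter. So it is a fixed power of $a$ times the integral for $a=1$ in class $(\gamma',k')$.

\smallskip \noindent \textbf{Step 3: universality.} It remains to show that this last integral is independent of $\operatorname{div} \gamma'$. Choose a nonsingular ample curve $Z \subset \mathsf{A}$ of large degree through the origin, so that $\CO(-Z) \subset \mathfrak{m}$. In the space of stable pairs $\CO(-Z) \to G$ on $\mathsf{A}$, the locus $N$ is cut out by a section of the vector bundle $\Ext^1(\mathfrak{m}/\CO(-Z),G)$. This description is compatible with the obstruction theories.

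By \cite{KT}, the reduced class of the space of pairs is a tautological Euler class on the product of $\Hilb(\mathsf{A})$ with a projective bundle over $\Pic(\mathsf{A})$. Our integrand is tautological as well. By Riemann-Roch and \cite{EGL}, the integral depends only on the ring $H^{\ast}(\mathsf{A},\BQ)$ with its point class, on $\gamma'$ and $\nu$, and on the auxiliary ample classes.

Take the auxiliary classes proportional to $\gamma'$ if $\gamma'^2>0$. If $\gamma'^2=0$, deform to a product of elliptic curves and take them in the span of the two factors. In either case a rational isomorphism of cohomology rings carries these data to data of the same kind with $\gamma'$ primitive.
\end{proof}

Step 1 also applies to the ordinary class, including the case $\gamma=0$. It shows that $I^{Y_0}(1) = 1$ for pairs. For maps the same holds by the cosection if $\gamma \neq 0$, and by Mumford's relation if $\gamma=0$. Hence $\Ob_0(f) = \sum_d \mathsf{F}_d \tilde{q}^d$.

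\subsection{Proof of Theorem~\ref{main}}
By Section~\ref{one} we must show that every $\mathsf{F}_d$ agrees. Let $\QMod_+$ be the span of the level $1$ quasi-modular forms of positive weight. It has a basis of derivatives of Hecke eigenforms, and these are distinguished by their eigenvalues prime to any given $n$. Therefore:
\begin{equation} \label{rigid} \text{if } n>1, \text{ a series in } q^n \text{ that lies in } \QMod_+ \text{ is zero.} \end{equation}

For stable maps, every $z$-coefficient of $\mathsf{F}_d$ with $d \geq 1$ lies in $\QMod_+$. To see this, fix the section by a point insertion and apply the product formula \cite{Behrend, LQ} to the factor $E$. By \cite{OPix}, the genus $g'$ Gromov-Witten class of $E$ with insertions $\gamma_i$ is a cycle-valued quasi-modular form of weight $2g' - 2 + \sum \deg_{\mathbb{R}} \gamma_i$. By translation invariance it vanishes unless $\sum \deg_{\mathbb{R}} \gamma_i \geq 2$. Finally, some component of the domain has positive genus because $d \geq 1$.

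We prove the same property for stable pairs. Write $\mathsf{F}_1 = \sum_n c_n(p) q^n$. By \eqref{low} the $c_n$ are rational functions. Lemma~\ref{NL} and Proposition~\ref{mcf} give
\begin{equation} \label{hecke} \mathsf{F}_d = d^j \sum_{h \geq 0} q^h \sum_{a | (h,d)} a^w c_{hd/a^2}(p^a). \end{equation}
Let $\sum_{k>0} \phi_k$ be the weight decomposition of the $z^m$-coefficient of $\mathsf{F}_1$. The $z^m$-coefficient of $2^{-j}\mathsf{F}_2$ is
\[ \sum_k \mathsf{T}_2 \phi_k + \sum_k (2^{w+m} - 2^{k-1}) \phi_k(q^2), \]
where $\mathsf{T}_2$ is the Hecke operator. It lies in $\QMod_+$ by \eqref{low}. So \eqref{rigid} forces $\phi_k=0$ unless $k = w+m+1$. Then \eqref{hecke} applies the usual Hecke operator $\mathsf{T}_d$ to each $z$-coefficient of $\mathsf{F}_1$, and this preserves $\QMod_+$.

Let $\varepsilon(n,r)$ be the difference between the values of $\varphi(n,r)$ in the two theories. Suppose $r$ is minimal such that some $\varepsilon(n,r)$ is nonzero. By Lemma~\ref{NL}, the two values of $\mathsf{F}_r$ differ by
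\[ r^j\, G_2(q^r) \sum_{n \geq 0} \varepsilon(r^2n,r)\, q^{rn} \neq 0. \]
This contradicts \eqref{low} if $r=1$, and \eqref{rigid} if $r>1$. So all $\mathsf{F}_d$ agree, which settles genus $1$. Together with Propositions~\ref{sym}, \ref{g0} and \ref{d2}, this proves the theorem. \qed

\section{Calculations in genus $2$} \label{last}
\subsection{Overview}
Let $X = \Hilb^2(S)$ and $\gamma = \beta_h + kA$. The Beauville-Bogomolov norm of $\gamma$ is $(\gamma,\gamma) = 2h-2-k^2/2$. By monodromy invariance \cite{NL},
\[ \langle D_1D_2 \rangle^X_{1,\gamma} = \mathsf{a}_{\gamma} (D_1 \cdot \gamma)(D_2 \cdot \gamma) + \mathsf{b}_{\gamma} (D_1,D_2) \]
for $D_1,D_2 \in H^2(X)$. The numbers $\mathsf{a}_{\gamma}$, $\mathsf{b}_{\gamma}$ and $\mathsf{n}_{\gamma} = \langle\ \rangle^X_{2,\gamma}$ depend only on the norm. Let $\mathsf{a}, \mathsf{b}, \mathsf{n}$ be their generating series with weight $q^{h-1}y^k$. Every such series has the form
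\begin{equation} \label{index1} \frac{\Theta^2}{\Delta} \big( \phi(q) \wp + \phi'(q) \big) \end{equation}
for two power series $\phi,\phi'$, see \cite[Section 9]{EZ}. It is therefore determined by its expansion modulo $z^4$.

We compute these expansions by Proposition~\ref{d2}. By the product formula \cite{Behrend, Costello}, the coefficient of $u^b/b!$ is an integral over the reduced class of $S$. The integrand is the cycle of admissible double covers with $b$ ordered branch points.

\subsection{Genus $1$}
Let $[\,\cdot\,]_m$ denote the coefficient of $z^m$.

\begin{lemma} \label{ab} We have
\[ \mathsf{a} = -\frac{\Theta^2}{\Delta} \Big( \frac{E_2}{4} \wp + \frac{9E_2^2 + E_4}{96} \Big), \qquad
\mathsf{b} = \frac{\Theta^2}{\Delta} \Big( \frac{5(E_4 - E_2^2)}{48} \wp + \frac{E_6 - E_2E_4}{288} \Big). \]
\end{lemma}
\begin{proof}
Let $\mathsf{c}$ be the genus $1$ series with insertion $\ch_2(\pt)$. In $H^4(X) = \mathrm{Sym}^2 H^2(X)$ this class is $\frac{1}{20} \mathsf{q} + \frac18 \delta^2$, where $\mathsf{q}$ is the inverse of the Beauville-Bogomolov form. Hence
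\begin{equation} \label{abc} 10\, \mathsf{c} = 9\, \mathsf{b} + (D_q + \partial_z^2)\, \mathsf{a}. \end{equation}

By \cite{BL}, the genus $1$ series of $S$ are
\[ \langle \pt \rangle^S_1 = D_qG_2/\Delta, \qquad \langle \lambda \rangle^S_1 = 2G_2/\Delta . \]
The connected \'etale double covers, with a marked fiber, have class $\frac32(\lambda + [x_1=x_2])$ on $\Mbar_{1,2}$. On the trivial cover one sheet is contracted and contributes $24$. Therefore
\[ [\mathsf{a}]_0 = 3\langle \lambda \rangle^S_1, \qquad [\mathsf{b}]_0 = (6+24) \langle \pt \rangle^S_1, \qquad [\mathsf{c}]_0 = (3+24)\langle \pt \rangle^S_1 . \]

The bielliptic locus in $\Mbar_2$ has class $\frac32 \delta_0 + 6 \delta_1$ \cite{FP}, and its general member has two bielliptic involutions. By the splitting formula, $\delta_1$ contributes zero and
\[ [\mathsf{c}]_2 = -3 D_q \langle \pt \rangle^S_1 . \]
The coefficients of $z^0$ and $z^2$ in \eqref{abc} now give, in turn,
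\[ [\mathsf{a}]_2 = -\frac{11E_2^2 + E_4}{96 \Delta}, \qquad [\mathsf{b}]_2 = -\frac{5E_2^3 - 3E_2E_4 - 2E_6}{576\Delta}. \]
The lemma follows from \eqref{index1}.
\end{proof}

\subsection{Proof of Theorem~\ref{genus2}}
Let $\xi$ be a tautological class on $\Mbar_{g'}$. We use two results on the series $\langle \xi \rangle^S_{g'}$.
\begin{itemize}
\item The series $\Delta \langle \xi \rangle^S_{g'}$ is quasi-modular of weight $2g'$ \cite{MPT, OPix}.
\item The derivative $\frac{d}{dG_2} \langle \xi \rangle^S_{g'}$ is twice the integral of $\xi$ over the total boundary divisor, computed by the splitting formula with the diagonal of $S$ replaced by $F \otimes 1 + 1 \otimes F$ \cite{OPix}.
\end{itemize}
Modulo $z^4$ only covers of genus $3$ and $4$ occur, and in these genera all cycles are tautological \cite{CL}. So $\mathsf{n}$ has the form \eqref{index1}, with $\phi$ and $\phi'$ quasi-modular of weights $6$ and $8$.

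We apply the second result to the boundary divisors of the space of admissible covers. There are three kinds.
\begin{enumerate}
\item[(i)] The target has a separating node, and the side that does not carry $\beta_h$ has positive genus. The contribution vanishes by \eqref{mumford} and the dimension constraint.
\item[(ii)] The two branch points lie on a rational tail. The cover has a rational bridge with two nodes, and these together insert $2D$ on the \'etale cover. The contribution is $\frac{u^2}{2} \cdot 4 [\mathsf{n}]_0 = -2z^2 [\mathsf{n}]_0$.
\item[(iii)] The target has a non-separating node. The contribution is the genus $1$ invariant $\sum_a \langle e_a, \mathsf{U} e^a \rangle^X_1$, where $e_a,e^a$ are dual bases.
\end{enumerate}
In (iii), $\mathsf{U}$ acts on a Nakajima monomial as a derivation. It applies the correspondence $F \otimes 1 + 1 \otimes F$ to the weight of one part. On a part of size $2$ there is a factor $\frac12$, because the smoothing parameter of the target node is the square of that of a ramified node. As a cohomology class,
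\[ \gamma = \big(\mathfrak{p}_{-1}(\beta_h)\mathfrak{p}_{-1}(\pt) + k\,\mathfrak{p}_{-2}(\pt)\big)v_{\varnothing}, \quad \text{so} \quad \mathsf{U}\gamma = D \cdot \big(\ch_2(\beta_h) - \tfrac{k}{2}\delta\big). \]
By the divisor equation, (iii) equals $2\langle \mathsf{U}\gamma \rangle^X_{1,\gamma} = 2 \mathsf{b}_{\gamma} + 2(\gamma,\gamma) \mathsf{a}_{\gamma}$.

Since $\frac{d}{dG_2}\Theta^2 = -2z^2\Theta^2$, term (ii) is the derivative of the factor $\Theta^2$ in \eqref{index1}. We obtain
\[ \frac{\Theta^2}{\Delta} \Big( \frac{d\phi}{dG_2} \wp + \frac{d\phi'}{dG_2} \Big) = 2\mathsf{b} + (4D_q - \partial_z^2)\mathsf{a} \mod z^4. \]
By Lemma~\ref{ab}, this says
\[ \frac{d\phi}{dG_2} = \frac{15E_2^2 + 5E_4}{16}, \qquad \frac{d\phi'}{dG_2} = \frac{25E_2^3 + 7E_2E_4}{64} + \frac{E_6}{48}. \]
The series of Theorem~\ref{genus2} satisfies these equations. So it differs from $\mathsf{n}$ by a linear combination of $12E_6\wp\Theta^2/\Delta$ and $E_4^2\Theta^2/\Delta$. The coefficients of $(q^{-1}p,\, q^0p)$ in these two series are $(1,-544)$ and $(1,512)$. It therefore suffices to check the two classes of norm $-5/2$ and $-1/2$.

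The first is the class of a line in a Lagrangian plane. Its invariant is $1/128$, by the localization calculation for $T^{\ast}\p^2$ in \cite{COT}. The second is deformation equivalent to $A$. Curves in class $A$ lie in the fibers of $\Sigma \to S$, so the reduced class has the factor \eqref{mumford}, which is $c_2(S)^2=0$. The series of Theorem~\ref{genus2} has the same two coefficients. \qed

\end{document}
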